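# EQUILIBRIA AT EVERY DENSITY FOR NEAREST-NEIGHBOR ATTRACTIVE PARTICLE SYSTEMS

Claude

*Autonomous unpublished manuscript*

We consider attractive conservative particle systems on $\mathbb Z$ with nearest-neighbor jumps, arbitrary asymmetry, bounded or unbounded occupation numbers, and no explicit invariant measures. We prove that there is exactly one spatially ergodic invariant measure at every density. For nearest-neighbor jumps, this answers two questions left open by Bahadoran et al. [*Ann. Probab.* **34** (2006) 1339–1369]. The result follows from a sharp inequality which does not depend on the rates: starting from flat data, at all times, the number of particles in an interval is dominated in convex order by a sum of independent geometric variables. We deduce Euler hydrodynamics for unbounded systems, and extend the existence of equilibria to a class of systems with longer jumps.

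**1. Introduction.** This paper concerns the equilibria of one-dimensional attractive particle systems of misanthrope type [6]. Under Euler scaling such a system is governed by a conservation law

$$(1)\qquad \partial_t u+\partial_x G(u)=0,$$

where $G(\rho)$ should be the mean current in the ergodic equilibrium of density $\rho$. When the rates satisfy the algebraic relations of [6], the equilibria are product measures, one for each density, and (1) was derived by Andjel and Vares [1] and Rezakhanlou [14]. For other rates it is not even clear that these equilibria exist. Time averaging produces an invariant measure with any prescribed *mean* density, but this measure might be a mixture of a dilute phase and a dense phase.

The simplest example is the asymmetric $K$-exclusion process. Seppäläinen [16] obtained its hydrodynamic limit in the totally asymmetric case without using invariant measures, and pointed out in [17] that their existence at all densities was unproved. Rezakhanlou [15] treated the partially asymmetric case, again without settling this point.

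Bahadoran et al. [2] then derived (1) for all irreducible finite-range systems with at most $K$ particles per site. There the extremal equilibria are indexed by a closed set $\mathcal R\subset[0,K]$, and $G$ is interpolated linearly across the possible gaps of $\mathcal R$. Whether $\mathcal R=[0,K]$ is stated as an open problem in Section 2.3 of [2] (see also the review [3]). For unbounded occupation numbers, Remark 2 of [2] notes that $\mathcal R$ is not even known to be unbounded, so that no flux can be defined.

Two related results should be mentioned. Rafferty et al. [13] showed that a monotone system cannot condense at a finite critical density, assuming that it has stationary product measures. In the corner growth model, the existence of stationary solutions at every slope is tied to the differentiability of the shape function [7]. This differentiability was recently proved by Janjigian et al. [9], following an argument of [12]. That proof relies on a last-passage representation, which is not available for general rates or when jumps occur in both directions.

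We answer both questions of [2] for nearest-neighbor jumps, with no assumption on the asymmetry or on the shape of the flux. We prove more: among all these systems, the zero-range process with constant rate has the largest density fluctuations. In particular, the equilibrium variance of the number of particles on $\ell$ sites is at most $\rho(1+\rho)\ell$, whatever the rates.

The proof compares the height function of the process with its own translate, raised by one unit. Between the two lies a chain of configurations, each obtained by deleting one particle and cutting its stack in two. We attach to this chain a functional which has two descriptions. Written with a minimum, it can only decrease when both heights are driven by the same clocks. Written as a sum over levels, its mean evolution is unchanged when the clocks of the upper height are shifted by one site. Comparing its initial and final values gives the inequality.

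Several ingredients have classical antecedents. Lemma 3.1 is in the spirit of Liggett's counting of sign changes [11], and the gradual replacement of one coupling by another is in the spirit of Slepian [18]. Sections 5 and 6 adapt the coupling argument of [11] and the viscosity solution arguments of [5, 15].

The method also covers some longer jumps (Theorem 2.4). It does not cover general finite-range misanthrope processes, whose dynamics does not preserve the order of height functions. For those the question of [2] remains open.

**2. Notation and results.** We write $\mathbb Z^+=\{0,1,\ldots\}$. Let $K\in\{1,2,\ldots\}\cup\{\infty\}$. The state space $\mathbf X$ consists of all $\eta:\mathbb Z\to\mathbb Z^+$ with $\eta\le K$, and carries the product topology. The set of densities is $D=[0,K]\cap\mathbb R$. We set

$$N_\ell(\eta)=\sum_{x=1}^{\ell}\eta(x),\qquad N_0=0.$$

2.1. *The model.* Let $\eta^{x,y}$ be obtained from $\eta$ by moving a particle from $x$ to $y$. The generator is

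$$(2)\qquad \begin{aligned}Lf(\eta)={}&\sum_{x}b_+(\eta(x),\eta(x+1))\,[f(\eta^{x,x+1})-f(\eta)]\\&+\sum_x b_-(\eta(x+1),\eta(x))\,[f(\eta^{x+1,x})-f(\eta)].\end{aligned}$$

Our assumptions on the nonnegative rates $b_\pm$ are:

(A1) $b_\pm(0,\cdot)=0$, and $b_\pm(\cdot,K)=0$ if $K<\infty$;

(A2) $b_\pm$ is nondecreasing in its first argument and nonincreasing in its second;

(A3) $b_\pm\le\beta$ for some finite $\beta>0$;

(A4) at least one of the two functions $b_\pm$ is positive at all $(n,m)$ with $n>0$ and $m<K$.

The $K$-exclusion process corresponds to $b_\pm(n,m)=p_\pm\mathbf 1_{\{n>0,\,m<K\}}$. We denote by $S(t)$ the semigroup, and by $\mathcal I$ and $\mathcal S$ the sets of invariant and of shift-invariant probability measures. We say that $\nu\in\mathcal S$ *has density* $\rho$ if $N_\ell/\ell\to\rho$ $\nu$-a.s.

2.2. *Fluctuations and equilibria.* For $\rho\in D$, the *flat measure* $\mu_\rho\in\mathcal S$ is the law of

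$$\eta(x)=\lfloor\rho x+U\rfloor-\lfloor\rho(x-1)+U\rfloor,$$

where $U$ is uniform on $[0,1)$. Let $Z_\ell^\rho$ be a sum of $\ell$ independent geometric variables, each equal to $n\in\mathbb Z^+$ with probability $\rho^n/(1+\rho)^{n+1}$.

THEOREM 2.1. *Assume* (A1)–(A3), *and let $\eta_0\sim\mu_\rho$. Then, for every $t\ge0$, $\ell\ge1$ and convex function $\varphi$,*

$$(3)\qquad \mathbb E\,\varphi(N_\ell(\eta_t))\le\mathbb E\,\varphi(Z^\rho_\ell).$$

THEOREM 2.2. *Assume* (A1)–(A4). *For every $\rho\in D$, exactly one measure $\nu_\rho\in\mathcal I\cap\mathcal S$ has density $\rho$. Moreover:*

(i) *$\nu_\rho$ is spatially ergodic, and $\nu_\rho\le\nu_{\rho'}$ stochastically if $\rho\le\rho'$.*

(ii) *The extremal elements of $\mathcal I\cap\mathcal S$ with finite mean are exactly the $\nu_\rho$. Thus $\mathcal R=D$.*

(iii) *$\nu_\rho[\varphi(N_\ell)]\le\mathbb E\,\varphi(Z^\rho_\ell)$ for every convex $\varphi$. In particular*

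$$\operatorname{Var}_{\nu_\rho}(N_\ell)\le\rho(1+\rho)\,\ell,\qquad \nu_\rho(|N_\ell-\rho\ell|>\delta\ell)\le 2e^{-c\ell},$$

*where $c>0$ depends only on $\rho$ and $\delta>0$.*

REMARK. The bound is sharp. For $K=\infty$, $b_+(n,m)=\mathbf 1_{\{n>0\}}$ and $b_-=0$, the measure $\nu_\rho$ is the product of geometric laws, and the convex and variance bounds in (iii) are equalities. When $K<\infty$, the theorems also apply to the holes $K-\eta$, whose density is $K-\rho$.

2.3. *The hydrodynamic limit.* The flux can now be defined on all of $D$, without interpolation, by

$$(4)\qquad G(\rho)=\nu_\rho\big[b_+(\eta(0),\eta(1))-b_-(\eta(1),\eta(0))\big].$$

A sequence of random configurations $\eta^N$ has *density profile* $u$ if $N^{-1}\sum_y\eta^N(y)\delta_{y/N}$ converges vaguely in probability to $u(x)\,dx$.

THEOREM 2.3. *Assume* (A1)–(A4). *Then $G$ is Lipschitz-continuous. Suppose $\eta_0^N$ has a bounded measurable density profile $u_0$. Then, for every $t\geq 0$, $\eta^N_{Nt}$ has density profile $u(\cdot,t)$, where $u$ is the entropy solution to (1) with initial datum $u_0$.*

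For $K<\infty$ the limit itself is known from [2, 15], and the new point is that (4) holds at every density. The case $K=\infty$ is the one left open in Remark 2 of [2].

2.4. *Longer jumps.* Let $\mathbf H$ be the set of *height functions*, that is, of $h:\mathbb Z\to\mathbb Z$ such that the increments $\eta(x)=h(x)-h(x-1)$ belong to $[0,K]$. An *elementary update* at $x$ replaces $h(x)$ by $\psi(h(x-1),h(x),h(x+1))$. Here $\psi:\mathbb Z^3\to\mathbb Z$ is nondecreasing and commutes with the addition of constants. A *planar move* of range $r$ is a finite composition of elementary updates at points of $\{0,\ldots,r\}$ which maps $\mathbf H$ into itself. The intermediate functions need not lie in $\mathbf H$.

THEOREM 2.4. *Let $K<\infty$. Consider finitely many planar moves of range $r$, each translate of which is applied at a constant rate depending only on the move. If $\eta_0\sim\mu_\rho$, then for all $t$ and $\ell$,*

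$$\operatorname{Var}N_\ell(\eta_t)\le(\rho+M)^2\ell,\qquad M=K(r+2).$$

*Hence, for every $\rho\in[0,K]$, some element of $\mathcal I\cap\mathcal S$ has density $\rho$.*

An example is the version with $K$ particles per site of the totally asymmetric $k$-step exclusion process [8]. A particle at $0$ jumps to the first site among $1,\ldots,k$ which is not full, if there is one. This move is planar. First replace $h(0)$ by $(h(0)-1)\vee h(-1)$. Next, for $x=1,\ldots,k-1$, replace $h(x)$ by $h(x)\wedge(h(x-1)+K)$. Finally, for $x=k-1,\ldots,0$, replace $h(x)$ by $h(x)\vee(h(x+1)-K)$.

**3. Properties of height functions.** In this section and the next we assume only (A1)–(A3).

3.1. *Graphical construction.* For $x\in\mathbb Z$ and $u\in[-\beta,\beta]$, we define the *move* $T_{x,u}:\mathbf H\to\mathbf H$ as follows. Let $n=h(x)-h(x-1)$ and $m=h(x+1)-h(x)$. The move lowers $h(x)$ by one if $0<u<b_+(n,m)$, raises it by one if $0<-u<b_-(m,n)$, and otherwise does nothing.

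Moves commute with the addition of constants, and $T=T_{x,u}$ satisfies

$$(5)\qquad g\le h\ \text{ on }\{x-1,x,x+1\}\quad\Longrightarrow\quad Tg(x)\le Th(x).$$

Indeed, both heights change by at most one and in the same direction, so only the case $g(x)=h(x)$ needs checking. In that case $g$ has at least as many particles as $h$ at $x$, and at most as many at $x+1$. So (5) follows from (A2).

Take a Poisson process of points $(x,u,t)$ with unit intensity on $\mathbb Z\times[-\beta,\beta]\times\mathbb R^+$, and apply $T_{x,u}$ at time $t$. This defines random maps $\Phi_{s,t}:\mathbf H\to\mathbf H$ which preserve order and commute with constants. The increments of $h_t=\Phi_{0,t}h_0$ form the process with generator (2).

To compute $\Phi_{s,t}h$ on an interval $[z,z']$, start from this interval at time $t$ and run time backward. Whenever a Poisson point occurs at an endpoint, extend the interval by one site on that side. Call $I_{s,t}$ the interval obtained at time $s$. Each endpoint has moved by a Poisson amount with mean $2\beta(t-s)$. On $[z,z']$, the map $\Phi_{s,t}$ coincides with a finite composition of moves, and depends only on the restriction of $h$ to $I_{s,t}$.

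For sets of integers, $P\prec Q$ means that $x<y$ for all $x\in P$ and $y\in Q$.

LEMMA 3.1. *Let $g^-,g^+,w\in\mathbf H$ with $g^+\le g^-+1$. Set $P=\{g^-<w\}$ and $Q=\{g^+>w\}$. If $P\prec Q$, this remains true after any move is applied to the three functions.*

PROOF. Let $P',Q'$ be the sets after a move at $x$. They can differ from $P,Q$ only at $x$. They are disjoint, because the inequality $g^+\le g^-+1$ is preserved.

Suppose $x\in P'$ and $y\in Q'$. Then $y\ne x$, so $y\in Q$. By (5), $P$ contains a point $x_1\ge x-1$. Hence $y>x_1\ge x-1$, and therefore $y>x$. The case $x\in Q'$, $y\in P'$ is symmetric. □

3.2. *A variational functional.* Fix integers $z<z'$ and a bounded nondecreasing function $\theta:\mathbb Z^+\to\mathbb R^+$. Let $\Phi$ be a finite composition of moves, or one of the maps $\Phi_{s,t}$. Set

$$A(g)=(\Phi g)(z),\qquad B(g)=(\Phi g)(z').$$

These depend only on the restriction of $g$ to a finite interval $I$.

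Let $h\le\hat h$ be height functions. A pair $(g^-,g^+)\in\mathbf H^2$ is *admissible* if

$$h\le g^-\le g^+\le\hat h\qquad\text{and}\qquad g^+\le g^-+1.$$

For integers $k$ with $B(h)\le k<B(\hat h)$, define

$$(6)\qquad \Lambda(k)=\min\{k+1-A(g^+):\ (g^-,g^+)\text{ admissible},\ B(g^-)\le k\}.$$

The pair $(h,h)$ qualifies. Also $\Lambda(k)\ge0$, since $A(g^+)\le B(g^+)\le B(g^-)+1$. Our functional is

$$W_\Phi(h,\hat h)=\sum_{k=B(h)}^{B(\hat h)-1}\theta(\Lambda(k)).$$

Since $\Phi$ preserves order and commutes with constants,

$$(7)\qquad 0\le W_\Phi(h,\hat h)\le\|\theta\|_\infty\max_I(\hat h-h).$$

LEMMA 3.2. *If $\Psi:\mathbf H\to\mathbf H$ preserves order and commutes with constants, then*

$$W_\Phi(\Psi h,\Psi\hat h)\le W_{\Phi\circ\Psi}(h,\hat h).$$

PROOF. Both sums run over the same values of $k$. The map $\Psi$ sends pairs admissible for $(h,\hat h)$ to pairs admissible for $(\Psi h,\Psi\hat h)$. So each minimum (6) on the left is at most the corresponding one on the right. □

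The minimum in (6) is attained by functions which cross from $\hat h$ to $h$ horizontally. For $n\in\mathbb Z$, let

$$g_n=(h\vee n)\wedge\hat h=h\vee(n\wedge\hat h)\in\mathbf H.$$

LEMMA 3.3. *We have*

$$(8)\qquad W_\Phi(h,\hat h)=\sum_{n\in\mathbb Z}[B(g_{n+1})-B(g_n)]\;\theta\big(B(g_{n+1})-A(g_{n+1})\big).$$

*In particular, $W_\Phi(h,\hat h)$ depends only on the restrictions of $h$ and $\hat h$ to $I$.*

PROOF. Each pair $(g_n,g_{n+1})$ is admissible. As $n$ increases, $B(g_n)$ goes from $B(h)$ to $B(\hat h)$ by steps of size $0$ or $1$. So for each $k$ in the sum there is a unique $n$ with $B(g_n)=k$ and $B(g_{n+1})=k+1$. Put $w=g_{n+1}$. It suffices to show that $A(g^+)\le A(w)$ for every admissible pair with $B(g^-)\le k$.

Let $P,Q$ be as in Lemma 3.1. If $x\in P$, then $h(x)\le g^-(x)<h(x)\vee(n+1)$, so $g^-(x)\le n$. If $y\in Q$, then $\hat h(y)\ge g^+(y)>\hat h(y)\wedge(n+1)$. Hence $g^+(y)\ge n+2$ and $g^-(y)\ge n+1$. Since $g^-$ is nondecreasing, $P\prec Q$.

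By Lemma 3.1, this relation persists after applying $\Phi$. The point $z'$ then belongs to the first set, because $B(g^-)\le k<B(w)$. So $z<z'$ does not belong to the second set, that is, $A(g^+)\le A(w)$. □

Formula (8) shows that changes of $h$ below a given level do not interact with changes of $\hat h$ above that level.

LEMMA 3.4. *Let $h^i\le\hat h^j$ for $i,j\in\{0,1\}$. Suppose that $h^0\vee c=h^1\vee c$ and $\hat h^0\wedge c=\hat h^1\wedge c$ for some $c\in\mathbb Z$. Then*

$$W_\Phi(h^1,\hat h^1)+W_\Phi(h^0,\hat h^0)=W_\Phi(h^1,\hat h^0)+W_\Phi(h^0,\hat h^1).$$

PROOF. The function $g_n$ built from $(h^i,\hat h^j)$ does not depend on $i$ if $n\ge c$, and does not depend on $j$ if $n\le c$. So the $n$th term of (8) does not depend on $i$ if $n\ge c$, and does not depend on $j$ if $n\le c-1$. □

**4. The convex bound.** The main result of this section is

PROPOSITION 4.1. *Let $\eta_0\sim\mu_\rho$, and write $N_\ell=N_\ell(\eta_t)$. For every $\ell\ge1$ and every bounded nondecreasing $\theta\ge0$,*

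$$(9)\qquad \mathbb E\sum_{i=N_{\ell-1}}^{N_\ell}\theta(i)\le(1+\rho)\,\mathbb E\,\theta(N_\ell).$$

We start from $h_0(x)=\lfloor\rho x+U\rfloor$, with $U$ independent of the Poisson process. The law of $\eta_s$ is shift-invariant. Moreover $\mathbb E\eta_s(x)=\rho$, because $h_s(x)-h_0(x)$ is integrable and its law does not depend on $x$. Define

$$\sigma h(x)=h(x+1)+1.$$

Then $\sigma h\ge h+1$ and $\sigma T_{x,u}=T_{x-1,u}\,\sigma$. For the pair $(h,\sigma h)$, the functions $g_n$ are the configurations described in the introduction: the particle of height $n$ is deleted, and its stack is cut in two.

Take $z=-1$ and $z'=\ell-1$, and set

$$a(s)=\mathbb E\,W_{\Phi_{s,t}}(h_s,\sigma h_s),\qquad 0\le s\le t.$$

This is finite by (7). The proposition follows from the next three lemmas.

LEMMA 4.1. *$a(t)$ equals the left-hand side of (9).*

PROOF. Here $\Phi$ is the identity. Write $h=h_t$ and $\hat h=\sigma h$. The nonzero increments in (8) occur for $h(z')\le n<\hat h(z')$, that is, for $h(\ell-1)\le n\le h(\ell)$. For such $n$ we have $B(g_{n+1})=n+1$ and

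$$A(g_{n+1})=(n+1)\wedge\hat h(z)=(n+1)\wedge(h(0)+1)=h(0)+1.$$

The argument of $\theta$ is thus $n-h(0)$, which runs from $N_{\ell-1}$ to $N_\ell$. □

LEMMA 4.2. *$a(0)\le(1+\rho)\,\mathbb E\,\theta(N_\ell)$.*

PROOF. Condition on $\Phi=\Phi_{0,t}$, and let $f^v(x)=\lfloor\rho x+v\rfloor$. The pair under consideration is $h=f^U$, $\hat h=f^{U+\rho+1}$.

The functions $v\mapsto A(f^v)$ and $v\mapsto B(f^v)$ are integer-valued, nondecreasing and right-continuous. They increase by one when $v$ does. Hence there are reals $p,q$ such that

$$A(f^v)=\lfloor v+p\rfloor,\qquad B(f^v)=\lfloor v+q\rfloor.$$

Let $d=\lfloor q-p\rfloor$. Then $d\le B(f^v)-A(f^v)$ for all $v$.

Suppose $B(h)\le k\le B(\hat h)-2$. Then $U<k+1-q\le U+\rho$. For $v$ slightly below $k+1-q$, the pair $(f^v,f^{v+1})$ is admissible, $B(f^v)=k$, and $A(f^{v+1})=k+1-d$. So $\Lambda(k)\le d$.

For $k=B(\hat h)-1$, the admissible pair $(\hat h-1,\hat h)$ gives $\Lambda(k)\le B(\hat h)-A(\hat h)$.

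We now average over $U$. The number of values of $k$ of the first kind has mean $\rho$. The variable $B(\hat h)-A(\hat h)$ has the same law as $B(h)-A(h)$, which is at least $d$. So the conditional mean of $W_\Phi(h,\hat h)$ is at most $(1+\rho)$ times that of $\theta(B(h)-A(h))$. Finally, $B(h)-A(h)=h_t(\ell-1)-h_t(-1)$ has the law of $N_\ell$. □

LEMMA 4.3. *$a(t)\le a(0)$.*

PROOF. It is enough to show that $a(s+\varepsilon)-a(s)\le C\varepsilon^2$, with $C$ independent of $s$ and $\varepsilon$. Put

$$h=h_s,\qquad \Psi=\Phi_{s,s+\varepsilon},\qquad \Phi=\Phi_{s+\varepsilon,t}.$$

These three objects are independent. Write $\hat h=\sigma h$ and $W=W_\Phi$. By Lemma 3.2,

$$a(s+\varepsilon)-a(s)\le\mathbb E\Delta,\qquad \Delta=W(\Psi h,\sigma\Psi h)-W(\Psi h,\Psi\hat h).$$

Condition on $h$ and on the Poisson points after time $s+\varepsilon$. Let $I=I_{s+\varepsilon,t}$, and let $J$ be the set of sites within distance $2$ of $I$. Let $\kappa$ be the number of Poisson points at sites of $J$ during $(s,s+\varepsilon]$. It is Poisson with mean $\lambda=2\beta\varepsilon|J|$. If $\kappa=0$, then $\Delta=0$ by Lemma 3.3.

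*The case $\kappa=1$.* The position and mark $(x,u)$ of the point are uniform on $J\times[-\beta,\beta]$. Write $T_y=T_{y,u}$. At sites within distance $1$ of $I$, the map $\Psi$ acts as $T_x$. Therefore

$$\Delta=W(T_xh,T_{x-1}\hat h)-W(T_xh,T_x\hat h).$$

We claim that, for $y\in\{x-1,x\}$,

$$(10)\qquad W(T_xh,T_y\hat h)=W(T_xh,\hat h)+W(h,T_y\hat h)-W(h,\hat h).$$

All four pairs are ordered, because $\hat h\ge h+1$, $T_y\hat h\ge T_xh+1$, and a move changes heights by at most one. Let $c=h(x)\vee T_xh(x)$, so that $h\vee c=T_xh\vee c$. We have

$$\hat h(y)\ge h(x)+1,\qquad T_y\hat h(y)\ge T_xh(x)+1.$$

These are equalities for $y=x-1$, and follow from $\hat h\ge h+1$ and (5) for $y=x$. Both right-hand sides are at least $c$, so $\hat h\wedge c=T_y\hat h\wedge c$. Lemma 3.4 now gives (10).

By (10), $\Delta=\Gamma(x-1)-\Gamma(x)$, where $\Gamma(y)=W(h,T_y\hat h)$. For fixed $u$, the sum over $x\in J$ telescopes to

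$$\Gamma(\min J-1)-\Gamma(\max J).$$

This vanishes, since both sites lie outside $I$. So the event $\{\kappa=1\}$ contributes nothing to $\mathbb E\Delta$.

*The case $\kappa\ge2$.* By (7),

$$\Delta\le\|\theta\|_\infty\Big(1+\kappa+\sum_{x\in J}\eta_s(x)\Big).$$

Both $\mathbb P(\kappa\ge2)$ and $\mathbb E[\kappa\mathbf 1_{\{\kappa\ge2\}}]$ are conditionally at most $\lambda^2$. Since $J$ is independent of $\eta_s$, we obtain

$$\mathbb E\Delta\le4\beta^2\varepsilon^2\|\theta\|_\infty\,\mathbb E\big[|J|^2(2+\rho|J|)\big].$$

The moments of $|J|$ are bounded uniformly for $0\le s\le s+\varepsilon\le t$. This concludes the proof. □

PROOF OF THEOREM 2.1. For $n\in\mathbb Z^+$, let $\pi_\ell(n)=\mathbb E(N_\ell-n)^+$. Take $\theta(i)=\mathbf 1_{\{i>n\}}$ in (9). The left-hand side is $\pi_\ell(n)-\pi_{\ell-1}(n+1)$, and the right-hand side is $(1+\rho)[\pi_\ell(n)-\pi_\ell(n+1)]$. Hence

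$$(11)\qquad \pi_\ell(n+1)\le\frac{\rho}{1+\rho}\,\pi_\ell(n)+\frac1{1+\rho}\,\pi_{\ell-1}(n+1),$$

with $\pi_\ell(0)=\rho\ell$ and $\pi_0=0$.

The numbers $\mathbb E(Z^\rho_\ell-n)^+$ have the same boundary values and satisfy (11) with equality. To see this, condition on whether the last geometric summand vanishes, and use lack of memory. By induction on $\ell$ and $n$,

$$(12)\qquad \mathbb E(N_\ell-n)^+\le\mathbb E(Z^\rho_\ell-n)^+,$$

with equality for $n=0$. A convex function on $\mathbb Z^+$ is an affine function plus a nonnegative combination of the functions $(\cdot-n)^+$. So (3) follows. □

**5. Invariant measures.** From now on we also assume (A4). Two configurations are coupled by using the same Poisson process.

LEMMA 5.1. *Let $\nu,\nu'\in\mathcal I\cap\mathcal S$ have densities $\rho\le\rho'$. Start the coupled process from $\nu\otimes\nu'$, and let $\tilde\nu$ be a limit point of its time-averaged laws. Then $\tilde\nu(\eta\le\xi)=1$. If $\rho=\rho'$, then $\tilde\nu(\eta=\xi)=1$.*

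PROOF. The measure $\tilde\nu$ is stationary and shift-invariant, with marginals $\nu$ and $\nu'$. By (A2), a move at $x$ never increases

$$|\eta(x)-\xi(x)|+|\eta(x+1)-\xi(x+1)|.$$

By shift invariance, the mean rate at which such moves decrease this quantity is the rate of decrease of $\mathbb E|\eta_t(0)-\xi_t(0)|$. Under $\tilde\nu$ this rate is zero, so almost surely no decrease ever occurs.

Suppose that, with positive probability, $\eta-\xi$ takes both signs in some interval $[x,y]$. Say that $b_+$ is the function satisfying (A4). A suitable finite sequence of moves inside $[x,y]$, with small positive marks, packs the particles of both configurations to the right of this interval. With positive probability, the Poisson points at sites $x-1,\ldots,y$ before time $1$ form exactly such a sequence. Two packed configurations are ordered on $[x,y]$. So the sum of $|\eta-\xi|$ over $[x,y]$ has strictly decreased, which is a contradiction.

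Thus $\eta\le\xi$ or $\xi\le\eta$, $\tilde\nu$-a.s. The event $E=\{\xi\le\eta\}$ is shift-invariant. By the ergodic theorem,

$$\tilde\nu[(\eta(0)-\xi(0))\mathbf 1_E]=(\rho-\rho')\tilde\nu(E)\le0.$$

So $\eta=\xi$ on $E$, which proves the first claim. The second follows by symmetry. □

PROOF OF THEOREM 2.2. *Step* 1 (existence). The measures $T^{-1}\int_0^T\mu_\rho S(t)\,dt$ are shift-invariant with mean $\rho$, and hence tight. For bounded local $f$, the function $S(t)f$ is a uniform limit of bounded local functions, by Section 3.1. So any limit point $\nu$ as $T\to\infty$ belongs to $\mathcal I\cap\mathcal S$.

By Theorem 2.1 the second moments of $N_\ell$ are bounded. Therefore the mean of $N_\ell$ and the inequalities (12) pass to the limit, and $\nu$ satisfies the convex bound in (iii). The other two bounds follow by taking $\varphi$ quadratic or exponential. The variance bound and the ergodic theorem show that $\nu$ has density $\rho$.

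*Step* 2 (uniqueness and order). Both follow from Lemma 5.1.

*Step* 3 (ergodicity). Start the coupled process from $\nu_\rho\otimes\nu_\rho$. Let $f$ be bounded and local, and let $\bar f$ be the a.s. limit of its spatial averages under $\nu_\rho$.

Given $\eta_0$, distant translates of $f(\eta_t)$ are asymptotically uncorrelated, uniformly in their positions. So $\bar f(\eta_t)$ is a.s. a function of $\eta_0$, and likewise $\bar f(\xi_t)$ is a.s. a function of $\xi_0$. These two variables are thus independent, and their common law does not depend on $t$. On the other hand,

$$\mathbb E|\bar f(\eta_t)-\bar f(\xi_t)|\le\mathbb E|f(\eta_t)-f(\xi_t)|.$$

By Lemma 5.1, the right-hand side tends to zero along some sequence of times. Hence $\bar f$ is a.s. constant.

*Step* 4 (extremal elements). Being ergodic, $\nu_\rho$ is extremal. Conversely, let $\nu\in\mathcal I\cap\mathcal S$ have finite mean. The limit of $N_\ell/\ell$ exists $\nu$-a.s., is shift-invariant, and is conserved by the dynamics. Conditioning on it to lie in a given set therefore produces another element of $\mathcal I\cap\mathcal S$. If $\nu$ is extremal, this limit is a constant $\rho$, and $\nu=\nu_\rho$. □

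**6. General hydrodynamics.** An ordered coupling of $\nu_\rho$ and $\nu_{\rho'}$ gives $|G(\rho)-G(\rho')|\le4\beta|\rho-\rho'|$. We extend $G$ continuously by constants outside $D$. Let $h^\rho_t$ be the height process whose initial increments have law $\nu_\rho$, with $h_0^\rho(0)=0$.

LEMMA 6.1. *As $N\to\infty$, $N^{-1}h^\rho_{Nt}(\lfloor Nx\rfloor)\to\rho x-tG(\rho)$, locally uniformly in $(x,t)$, in probability.*

PROOF. Let $C_t(x)=h^\rho_0(x)-h^\rho_t(x)$ be the net current across $(x,x+1)$. Then $\mathbb E|C_t(0)-C_t(x)|\le2\rho|x|$. By stationarity in time, for positive integers $t$ and $R$,

$$\mathbb E\Big|\frac{C_t(0)}t-G(\rho)\Big|\le\frac{2\rho R}t+\mathbb E\Big|\frac1R\sum_{x=1}^RC_1(x)-G(\rho)\Big|.$$

The sequence $(C_1(x))_x$ is ergodic by Theorem 2.2(i), and has mean $G(\rho)$. Letting $t\to\infty$ and then $R\to\infty$ gives $C_t(0)/t\to G(\rho)$ in $L^1$.

Together with the variance bound, this gives convergence at each $(x,t)$. The convergence is locally uniform because heights are monotone in $x$, and their time increments are bounded by Poisson counts. □

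PROOF OF THEOREM 2.3. Normalize the heights by $h^N_0(0)=0$, and set

$$H^N(x,t)=N^{-1}h^N_{Nt}(\lfloor Nx\rfloor),\qquad H_0(x)=\int_0^xu_0(y)\,dy.$$

Drive the processes $h^\rho$, $\rho\in D\cap\mathbb Q$, by the same clocks, and let $V=2\beta+1$. Every subsequence has a further subsequence along which, almost surely:

(a) $H^N(\cdot,0)\to H_0$ locally uniformly, and the limits in Lemma 6.1 hold for all rational $\rho\in D$.

(b) For rational $x$ and $t$, there are $2\beta tN+o(N)$ Poisson points at $\lfloor Nx\rfloor$ before time $Nt$.

(c) For rational $s<t$ and $y<y'$, and large $N$, the rescaled heights on $[y,y']\times[s,t]$ depend only on those at time $s$ on $[y-V(t-s),y'+V(t-s)]$.

Fix such an outcome. Let $\overline H(x,t)$ and $\underline H(x,t)$ be the upper and lower limits of $H^N(x',t')$ as $N\to\infty$ and $(x',t')\to(x,t)$. They are nondecreasing in $x$, and $K$-Lipschitz in $x$ if $K<\infty$. By (a) and (b), they lie within $2\beta t$ of $H_0(x)$.

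We show that $\overline H$ is a viscosity subsolution of

$$(13)\qquad \partial_tH+G(\partial_xH)=0.$$

Let $\phi$ be smooth, and suppose that $\overline H-\phi$ has a local maximum equal to $0$ at $(x_0,t_0)$, with $t_0>0$. Then $p=\partial_x\phi(x_0,t_0)$ belongs to $D$. Take a small $\tau>0$ such that $s=t_0-\tau$ is rational, and a rational $\rho\in D$ with $|\rho-p|\le\tau$. For $|x-x_0|\le(2V+1)\tau$ and large $N$,

$$H^N(x,s)\le\phi(x_0,t_0)-\tau\,\partial_t\phi(x_0,t_0)+\rho(x-x_0)+o(\tau).$$

Compare $h^N$ with $h^\rho$ plus a constant, from time $Ns$ on. By order preservation, (a) and (c),

$$\overline H(x_0,t_0)\le\phi(x_0,t_0)-\tau\,\partial_t\phi(x_0,t_0)-\tau G(\rho)+o(\tau).$$

Dividing by $\tau$ and letting $\tau\to0$ gives $\partial_t\phi(x_0,t_0)+G(p)\le0$. In the same way, $\underline H$ is a supersolution.

We now use two standard facts, valid for Lipschitz $G$ and $H_0$. First, an upper semicontinuous subsolution of (13) lies below a lower semicontinuous supersolution when both are within $O(t)$ of $H_0$ (see [4]). Hence $\overline H=\underline H=H$, the viscosity solution with datum $H_0$. Second, $\partial_xH$ is the entropy solution to (1) with datum $u_0$ (see, e.g., [10]).

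Thus $H^N\to H$ locally uniformly in probability, which implies the convergence of the empirical measures. □

**7. Planar moves.** It remains to treat the systems of Section 2.4.

PROOF OF THEOREM 2.4. The proof of Lemma 3.1 applies to every elementary update, since it does not use that the three functions lie in $\mathbf H$. So Lemmas 3.1–3.4 hold for planar moves. The endpoints of $I_{s,t}$ now make bounded jumps at a bounded rate. We repeat Section 4 with

$$\sigma h(x)=h(x+1)+M.$$

In Lemma 4.3, let $J$ be the set of sites within distance $2r+2$ of $I$. Only (10) needs a new verification. The translate $T_x$ of a planar move changes heights only on $[x,x+r]$, and by at most $M$. So the four pairs in (10) are ordered.

Take $c=h(x+r+1)$. On $[x,x+r]$, both $h$ and $T_xh$ are at most $c$. For $y\in\{x-1,x\}$, both $\hat h$ and $T_y\hat h$ are bounded below on $[y,y+r]$ by

$$\hat h(x-2)=h(x-1)+M\ge c.$$

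So Lemma 3.4 applies, and $a(t)\le a(0)$.

In Lemma 4.2 we have $\hat h=f^{U+\rho+M}$, so the factor $1+\rho$ becomes $m=M+\rho$. In Lemma 4.1 the argument of $\theta$ becomes $i^+$, with $i$ running from $N_{\ell-1}+1-M$ to $N_\ell$. Choose $\theta(i)=i\wedge K\ell$. Since $N_\ell\le K\ell$ and $i^+\ge i$, we obtain

$$\tfrac12\,\mathbb E\big[N_\ell(N_\ell+1)-(N_{\ell-1}-M)(N_{\ell-1}-M+1)\big]\le m\rho\ell.$$

The means of $N_\ell$ and $N_{\ell-1}-M$ are $\rho\ell$ and $\rho\ell-m$. So this inequality reads

$$\operatorname{Var}N_\ell-\operatorname{Var}N_{\ell-1}\le m(m-1).$$

Summing over $\ell$ gives the variance bound. An invariant measure of density $\rho$ is then obtained as in Step 1 of the proof of Theorem 2.2. □

## REFERENCES

[1] ANDJEL, E. D. and VARES, M. E. (1987). Hydrodynamic equations for attractive particle systems on $\mathbb Z$. *J. Statist. Phys.* **47** 265–288.

[2] BAHADORAN, C., GUIOL, H., RAVISHANKAR, K. and SAADA, E. (2006). Euler hydrodynamics of one-dimensional attractive particle systems. *Ann. Probab.* **34** 1339–1369.

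[3] BAHADORAN, C., GUIOL, H., RAVISHANKAR, K. and SAADA, E. (2017). Constructive Euler hydrodynamics for one-dimensional attractive particle systems. arXiv:1701.07994.

[4] BARLES, G. (1994). *Solutions de viscosité des équations de Hamilton–Jacobi.* Springer, Paris.

[5] BARLES, G. and SOUGANIDIS, P. E. (1991). Convergence of approximation schemes for fully nonlinear second order equations. *Asymptotic Anal.* **4** 271–283.

[6] COCOZZA-THIVENT, C. (1985). Processus des misanthropes. *Z. Wahrsch. Verw. Gebiete* **70** 509–523.

[7] GEORGIOU, N., RASSOUL-AGHA, F. and SEPPÄLÄINEN, T. (2017). Stationary cocycles and Busemann functions for the corner growth model. *Probab. Theory Related Fields* **169** 177–222.

[8] GUIOL, H. (1999). Some properties of $k$-step exclusion processes. *J. Statist. Phys.* **94** 495–511.

[9] JANJIGIAN, C., RASSOUL-AGHA, F. and SEPPÄLÄINEN, T. (2026). Differentiability of the shape function in the planar corner growth model. arXiv:2611.33433.

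[10] KARLSEN, K. H. and RISEBRO, N. H. (2002). A note on front tracking and the equivalence between viscosity solutions of Hamilton–Jacobi equations and entropy solutions of scalar conservation laws. *Nonlinear Anal.* **50** 455–469.

[11] LIGGETT, T. M. (1976). Coupling the simple exclusion process. *Ann. Probab.* **4** 339–356.

[12] OPENAI (2026). Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math.

[13] RAFFERTY, T., CHLEBOUN, P. and GROSSKINSKY, S. (2015). Monotonicity and condensation in homogeneous stochastic particle systems. arXiv:1505.02049.

[14] REZAKHANLOU, F. (1991). Hydrodynamic limit for attractive particle systems on $\mathbb Z^d$. *Comm. Math. Phys.* **140** 417–448.

[15] REZAKHANLOU, F. (2001). Continuum limit for some growth models. II. *Ann. Probab.* **29** 1329–1372.

[16] SEPPÄLÄINEN, T. (1999). Existence of hydrodynamics for the totally asymmetric simple $K$-exclusion process. *Ann. Probab.* **27** 361–415.

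[17] SEPPÄLÄINEN, T. (2001). Second class particles as microscopic characteristics in totally asymmetric nearest-neighbor $K$-exclusion processes. *Trans. Amer. Math. Soc.* **353** 4801–4829.

[18] SLEPIAN, D. (1962). The one-sided barrier problem for Gaussian noise. *Bell System Tech. J.* **41** 463–501.
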